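\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[The Balmu\c{s}--Montaldo--Oniciuc conjecture]{The Balmu\c{s}--Montaldo--Oniciuc conjecture holds for all hypersurfaces and fails in high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By studying the complex singularities of the Gauss and Codazzi equations along a gradient line of the mean curvature, we prove that biharmonic hypersurfaces in spheres have constant mean curvature in every dimension. We also construct, for every $n\geq 43$, an explicit compact $n$-dimensional biharmonic submanifold of a sphere whose mean curvature is not constant. Thus the 2008 conjecture of Balmu\c{s}--Montaldo--Oniciuc is true in codimension one and false in general.
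\end{abstract}

\maketitle

\section{Introduction}

A map $\phi:(M^n,g)\to(N,h)$ with tension field $\tau(\phi)$ is biharmonic if it is a critical point of the bi-energy
\[
E_2(\phi)=\frac12\int_{M^n}|\tau(\phi)|^2\,d\mu_g .
\]
By the first variation formula of Jiang \cite{J}, this means that
\begin{equation}\label{EL}
-\Delta^\phi\tau(\phi)=\sum_{i=1}^n R^N(d\phi(e_i),\tau(\phi))\,d\phi(e_i),
\end{equation}
where $\Delta^\phi=-\tr(\nabla^\phi)^2$. A biharmonic submanifold is an isometric immersion satisfying \eqref{EL}. In this case $\tau(\phi)=n\vec H$, where $\vec H$ is the mean curvature vector, and one says that the mean curvature is constant if $|\vec H|$ is constant. All manifolds in this paper are connected.

In 2008, Balmu\c{s}--Montaldo--Oniciuc \cite{BMO1} made the following conjecture.

\begin{conjecture}
The mean curvature of a biharmonic submanifold $M^n$ of the unit sphere $\mathbb S^{n+p}$ is constant.
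\end{conjecture}

For $p=1$, the cases $n=2,3,4,5$ are due to Caddeo--Montaldo--Oniciuc \cite{CMO}, Balmu\c{s}--Montaldo--Oniciuc \cite{BMO2}, Guan--Li--Vrancken \cite{GLV} and Fu--Hong--Zhan \cite{FHZ}, respectively. For $p=1$ and general $n$, Fu--Hong--Yang \cite{FHY} recently obtained the conclusion when $|\vec H|^2\geq 4(n-1)/(n(n+8))$ at some point; Wang \cite{Wa} has the same criterion with strict inequality. For $p>1$, the known cases include Wintgen ideal submanifolds (see Maeta \cite{M}) and surfaces with flat normal bundle in $\mathbb S^4$ (Andronic--Montaldo--Oniciuc--Sanna \cite{AMOS}).

Our first theorem proves the conjecture for $p=1$ and all $n$. It is local and needs no further hypothesis.

\begin{theorem}\label{thm1}
For every $n$, biharmonic hypersurfaces in $\mathbb S^{n+1}$ have constant mean curvature.
\end{theorem}

By Proposition \ref{char} below, it follows that a non-minimal hypersurface of $\mathbb S^{n+1}$ is biharmonic exactly when its mean curvature is constant and its second fundamental form has squared length $n$.

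Our second theorem disproves the conjecture for unrestricted $p$, even for compact submanifolds.

\begin{theorem}\label{thm2}
There is a real analytic immersion
\[
\phi:M^{43}=SU(4)\times\mathbb T^{27}\times(\mathbb R/2\pi\mathbb Z)\longrightarrow\mathbb S^{1151}
\]
which is biharmonic for the induced metric and satisfies
\[
43\,|\vec H|=\frac{288}{289}\,|\cos s|,
\]
where $s$ is the coordinate on the last factor. For every $n>43$, the manifold $M^{43}\times\mathbb S^{n-43}$ can also be immersed in a unit sphere as a biharmonic submanifold with non-constant mean curvature.
\end{theorem}

We do not claim that this dimension or codimension is the smallest possible. In particular, our results do not decide the case $p=2$.

Two related problems are Chen's conjecture and its hyperbolic version, which assert that biharmonic submanifolds of Euclidean and hyperbolic spaces are minimal. For hypersurfaces both are proved in \cite{FHY} and in \cite{Wa}; the paper \cite{FHY} credits an earlier proof of the Euclidean case to Abraham. Together with these results, Theorem \ref{thm1} shows that the theorem of \cite{GLV} holds in every dimension and in every space form. We prove nothing about these two conjectures in higher codimension.

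Like \cite{GLV,FHZ,FHY,Wa}, our proof of Theorem \ref{thm1} starts from the ordinary differential equations satisfied by the principal curvatures along a gradient line of the mean curvature. The first two of these papers use elimination, and the last two continue the solution in real time. We show instead that a solution lies on an algebraic curve, and that the mean curvature has no pole on the corresponding compact Riemann surface.

Section 2 collects the equations that we need. In Section 3 we prove that their solutions lie on algebraic curves. Theorem \ref{thm1} is proved in Section 4. Theorem \ref{thm2} is proved in Section 5, which is independent of Sections 3 and 4.

\section{Preliminaries}

We write $\Delta=-\operatorname{div}\operatorname{grad}$ for the Laplacian on functions, and $\ii=\sqrt{-1}$. For a hypersurface $M^n$ of $\mathbb S^{n+1}$ with a local unit normal field, $A$ denotes the Weingarten operator, $H=\frac1n\tr A$ and $S=\tr A^2$. The normal and tangential parts of \eqref{EL} give the following standard characterization (see \cite{J,BMO2,FH}).

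\begin{proposition}\label{char}
A hypersurface $M^n$ of $\mathbb S^{n+1}$ is biharmonic if and only if
\[
\Delta H+HS=nH,\qquad 2A\operatorname{grad}H+nH\operatorname{grad}H=0 .
\]
\end{proposition}

Suppose that $M^n$ is biharmonic and $H$ is not constant. We work on an open set where $\operatorname{grad}H\neq0$ and the principal curvatures have constant multiplicities. There $e_1=\operatorname{grad}H/|\operatorname{grad}H|$ is a principal direction, with principal curvature $\lambda=-nH/2$. This is impossible if $n=1$, so $n\geq2$. Complete $e_1$ to an orthonormal frame with $Ae_i=\lambda_ie_i$, and put $\omega_i=\omega_{ii}^1=\langle\nabla_{e_i}e_i,e_1\rangle$. Until the end of Section 4 the indices $i,j$ of $\lambda_i$ and $\omega_i$ run from $2$ to $n$, and a prime denotes differentiation along $e_1$. We have
\begin{equation}\label{trace}
\sum_i\lambda_i=-3\lambda,\qquad S=\lambda^2+\sum_i\lambda_i^2,\qquad\text{and we set}\quad T=\sum_i\omega_i .
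\end{equation}

\begin{lemma}[\cite{FH}; see also {\cite[Proposition 3.3]{FHZ}}]\label{ode}
In this situation $\lambda'\neq0$, and
\begin{align}
\lambda_i'&=(\lambda_i-\lambda)\omega_i,\label{cod}\\
\omega_i'&=\omega_i^2+\lambda\lambda_i+1,\label{gau}\\
\lambda''&=T\lambda'+\lambda(S-n).\label{bih}
\end{align}
\end{lemma}

In arbitrary codimension we use the following well-known form of \eqref{EL}.

\begin{lemma}\label{amb}
Let $\phi:M^n\to\mathbb S^N\subset\mathbb R^{N+1}$ be an isometric immersion, and regard $\tau=n\vec H=(n-\Delta)\phi$ as an $\mathbb R^{N+1}$-valued function. Then $\phi$ is biharmonic if and only if
\[
(n-\Delta)\tau=|\tau|^2\phi .
\]
\end{lemma}

\begin{proof}
Since $\tau$ is normal to $M^n$, the right side of \eqref{EL} is $-n\tau$. The connection is $\nabla^\phi_XV=X(V)+\langle d\phi(X),V\rangle\phi$. Hence $\nabla_X^\phi\tau=X(\tau)$, and
\[
-\Delta^\phi\tau=-\Delta\tau+\langle d\phi,d\tau\rangle\phi=-\Delta\tau-|\tau|^2\phi .\qedhere
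\]
\end{proof}

\section{Biharmonic hypersurfaces in $\mathbb S^{n+1}$}

In this section and the next, $(\lambda_i,\omega_i)$ is a real solution of \eqref{trace}--\eqref{bih} on an open interval $I$. By \eqref{trace}, equations \eqref{cod} and \eqref{gau} form an autonomous polynomial system, so the solution is real analytic. We regard all functions as elements of the field of fractions of the ring of complex-valued real analytic functions on $I$. Our aim is to show that the subfield
\[
\mathcal F=\mathbb C(\lambda_2,\dots,\lambda_n,\omega_2,\dots,\omega_n),
\]
which is closed under differentiation, has transcendence degree at most one.

Summing \eqref{cod} gives
\begin{equation}\label{lp}
-3\lambda'=\sum_i(\lambda_i-\lambda)\omega_i .
\end{equation}
We differentiate this and use \eqref{cod}--\eqref{bih} to get
\begin{equation}\label{con}
\sum_i(\lambda_i-\lambda)(2\omega_i^2+\lambda\lambda_i+1)+2T\lambda'+3\lambda(S-n)=0 .
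\end{equation}
This constraint also appears in \cite{FHY}. By \eqref{trace} and \eqref{lp}, its left side is a cubic form in the $\lambda_i,\omega_i$ plus the linear term $-(4n+2)\lambda$.

Let $\gamma=(\gamma_1,\gamma_2,\gamma_3):I\to\mathbb S^2\subset\mathbb R^3$ be a unit speed curve with geodesic curvature $\lambda$. It is real analytic, and $\bt=\gamma'$, $\bn=\gamma\times\bt$ satisfy
\[
\bt'=\lambda\bn-\gamma,\qquad \bn'=-\lambda\bt .
\]
The next lemma expresses the $\lambda_i$ by the formula that is familiar for profile curves of cohomogeneity one hypersurfaces (see \cite{MORS}). Related facts are the conserved quantities in \cite[Section 3]{FHY} and the description of Euclidean biconservative hypersurfaces in \cite{BSV}.

\begin{lemma}\label{vec}
There are constant unit vectors $u_i\in\mathbb R^3$ such that $\langle u_i,\gamma\rangle>0$ and
\begin{equation}\label{ratio}
\omega_i=-\frac{\langle u_i,\bt\rangle}{\langle u_i,\gamma\rangle},\qquad
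\lambda_i=-\frac{\langle u_i,\bn\rangle}{\langle u_i,\gamma\rangle}.
\end{equation}
The constants $c_{ij}=\langle u_i,u_j\rangle^2\in[0,1]$ satisfy
\begin{equation}\label{angle}
(1+\omega_i\omega_j+\lambda_i\lambda_j)^2=c_{ij}(1+\omega_i^2+\lambda_i^2)(1+\omega_j^2+\lambda_j^2).
\end{equation}
If $c_{ij}=1$, then $u_i=u_j$, $\lambda_i=\lambda_j$ and $\omega_i=\omega_j$.
\end{lemma}

\begin{proof}
By \eqref{cod} and \eqref{gau}, the vector $w_i=\gamma-\omega_i\bt-\lambda_i\bn$ satisfies $w_i'=\omega_iw_i$. So $u_i=w_i/|w_i|$ is constant. Taking inner products gives all the assertions; note that $u_i=-u_j$ is excluded by $\langle u_i,\gamma\rangle>0$ and $\langle u_j,\gamma\rangle>0$.
\end{proof}

\begin{lemma}\label{alg}
The transcendence degree of $\mathcal F$ over $\mathbb C$ is at most one.
\end{lemma}

\begin{proof}
Write $\mathbb C(\gamma)=\mathbb C(\gamma_1,\gamma_2,\gamma_3)$. Since $\gamma$ is non-constant and $|\gamma|=1$, this field has transcendence degree one or two. There are three cases.

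\medskip\noindent
\textbf{Case (i).} \emph{All the $u_i$ are equal.} Then $\lambda_i=-3\lambda/(n-1)$ and $\mathcal F=\mathbb C(\lambda,\omega_2)$. Equation \eqref{con} is a polynomial relation between $\lambda$ and $\omega_2$, and it is nontrivial because of its linear term.

\medskip\noindent
\textbf{Case (ii).} \emph{$\mathbb C(\gamma)$ has transcendence degree one.} Let $z$ be a non-constant component of $\gamma$. Differentiating the minimal equation of $\gamma_l$ over $\mathbb C(z)$ gives $\gamma_l'=R_lz'$ with $R_l\in\mathbb C(\gamma)$, for $l=1,2,3$. Since $(z')^2\sum_lR_l^2=1$, the components of $\bt$ and $\bn$ are algebraic over $\mathbb C(\gamma)$. By \eqref{ratio}, so is every element of $\mathcal F$.

\medskip\noindent
\textbf{Case (iii).} \emph{The $u_i$ are not all equal, and $\mathbb C(\gamma)$ has transcendence degree two.} We show in four steps that this cannot happen.

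\smallskip\noindent
\emph{Step 1: a cubic equation.} After a rotation, $u_2=(0,0,1)$. Put
\[
J=\{i:u_i=u_2\},\qquad m=|J|\geq1,\qquad k=n-1-m\geq1,
\]
\[
x=\gamma_3,\qquad \zeta=\gamma_1+\ii\gamma_2,\qquad a=\langle u_2,\bt\rangle,\qquad b=\langle u_2,\bn\rangle .
\]
As $\gamma_1-\ii\gamma_2=(1-x^2)/\zeta$, we have $\mathbb C(\gamma)=\mathbb C(x,\zeta)$. So $x$ and $\zeta$ are algebraically independent. Moreover,
\begin{equation}\label{ab}
a^2+b^2=1-x^2,\qquad x'=a,\qquad a'=\lambda b-x,\qquad b'=-\lambda a .
\end{equation}
From $u_2=x\gamma+a\bt+b\bn$ and $\gamma\times u_2=a\bn-b\bt$ we get
\begin{equation}\label{tn}
\bt=\frac{a(u_2-x\gamma)-b\,\gamma\times u_2}{1-x^2},\qquad
\bn=\frac{b(u_2-x\gamma)+a\,\gamma\times u_2}{1-x^2}.
\end{equation}

Let $\mathcal O$ be the ring of rational functions of $x$, with coefficients in $\mathbb C(\zeta)$, that have no pole at $x=0$. For $i\notin J$ write $u_i=(\operatorname{Re}p_i,\operatorname{Im}p_i,h_i)$. Then $p_i\neq0$, and $\langle u_i,\gamma\rangle\in\mathcal O$ takes the nonzero value $\frac12(\bar p_i\zeta+p_i\zeta^{-1})$ at $x=0$. By \eqref{ratio} and \eqref{tn}, $\omega_i$ and $\lambda_i$ are then linear forms in $a,b$ with coefficients in $\mathcal O$. For $i\in J$ we have $\omega_i=-a/x$ and $\lambda_i=-b/x$.

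Multiply \eqref{con} by $x^3$, and multiply its linear term also by $(a^2+b^2)/(1-x^2)=1$. The result is an equation $\Psi(a,b)=0$, where $\Psi$ is a cubic form with coefficients in $\mathcal O$. When we put $x=0$ in the coefficients, the forms $x\lambda$, $xT$, $x^2\lambda'$ and $x^2S$ become
\[
\frac m3\,b,\qquad -ma,\qquad -\frac{m(m+3)}9\,ab,\qquad \frac{m(m+9)}9\,b^2 .
\]
Therefore $\Psi$ becomes
\begin{equation}\label{cubic}
\begin{aligned}
\Psi_0(a,b)&=-\frac{m(m+3)}3\,b\Big(2a^2-\frac m3b^2\Big)+\frac{2m^2(m+3)}9\,a^2b+\frac{m^2(m+9)}9\,b^3\\
&=\frac{2m}9\,b\,\big((m^2-9)a^2+m(m+6)b^2\big).
\end{aligned}
\end{equation}
In particular $\Psi$ is not the zero form. As $a=x'$ is not identically zero, $b/a$ is algebraic over $\mathbb C(x,\zeta)$. By \eqref{ab}, so are $a$ and $b$.

\smallskip\noindent
\emph{Step 2: Puiseux expansions.} The field $\mathcal L=\mathbb C(x,\zeta,a,b)$ contains $\mathcal F$, is closed under differentiation, and is a finite extension of $\mathbb C(x,\zeta)$. By the Newton--Puiseux theorem, it embeds over $\mathbb C(x,\zeta)$ in the field of formal Puiseux series in $x$ with coefficients in an algebraic closure of $\mathbb C(\zeta)$. We write $O(x^r)$ for a series of order at least $r$ and $o(x^r)$ for a series of order greater than $r$. If $z=O(1)$, its constant term is denoted by $\hat z$.

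Suppose that the smaller of the orders of $a$ and $b$ is $r<0$, and let $a_r,b_r$ be the coefficients of $x^r$. Then $a_r^2+b_r^2=0$ by \eqref{ab}, and hence
\[
0=\Psi_0(a_r,b_r)=\frac{2m}9(6m+9)\,b_r^3 .
\]
This gives $a_r=b_r=0$, which is absurd. So $a,b=O(1)$. It follows that $\zeta'=O(1)$, and that $\lambda_i,\omega_i=O(1)$ for $i\notin J$.

For $z\in\mathcal L$ we have $z'=a\,\partial_xz+\zeta'\,\partial_\zeta z$, where $\partial_\zeta$ acts on the coefficients. Indeed, the two sides are derivations that agree on $\mathbb C(x,\zeta)$, and $\mathcal L$ is algebraic over this field. Consequently
\begin{equation}\label{rule}
z=z_rx^r+o(x^r)\quad\Longrightarrow\quad z'=r\hat az_rx^{r-1}+o(x^{r-1}).
\end{equation}
In particular $b'=o(x^{-1})$. On the other hand, $\lambda=mb/(3x)+O(1)$ gives
\[
b'=-\lambda a=-\frac m3\,\hat a\hat b\,x^{-1}+o(x^{-1}).
\]
So $\hat a\hat b=0$. Now $\Psi_0(\hat a,\hat b)=0$ and \eqref{ab} give $\hat b=0$ and $\hat a=\pm1$. Thus $\lambda$ and $\lambda_2$ are $o(x^{-1})$, and
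\begin{equation}\label{orders}
S=o(x^{-2}),\qquad \omega_2=-\hat ax^{-1}+o(x^{-1}),\qquad T=-m\hat ax^{-1}+o(x^{-1}).
\end{equation}

\smallskip\noindent
\emph{Step 3: the constant term of \eqref{con}.} If $\lambda$ had order $r\in(-1,0)$, the coefficient of $x^{r-2}$ in \eqref{bih} would give $r(r-1)=-mr$, so that $r=1-m$ would be an integer. Hence $\lambda=O(1)$. By \eqref{trace}, also $\lambda_2=O(1)$ and $S=O(1)$. By \eqref{rule}, $\lambda'=o(x^{-1})$. Put $C=\hat\lambda(\hat S-n)$.

If $z\in\mathcal L$ has leading term $z_rx^r$ with $r>-1$, then by \eqref{rule} and \eqref{orders} the series $z'-Tz$ and $z'-\omega_2z$ have the nonzero leading terms
\[
(r+m)\hat az_rx^{r-1}\qquad\text{and}\qquad(r+1)\hat az_rx^{r-1},
\]
respectively. We apply this first to $z=\lambda'$ and then to $z=\lambda_2-\lambda$, which satisfy
\[
\lambda''-T\lambda'=C+o(1),\qquad (\lambda_2-\lambda)'-\omega_2(\lambda_2-\lambda)=-\lambda' .
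\]
Whether or not $C$ vanishes, we obtain
\[
\lambda'=\frac{\hat aC}{m+1}\,x+o(x),\qquad \lambda_2-\lambda=-\frac{C}{3(m+1)}\,x^2+o(x^2).
\]
So in \eqref{con} the summands with $i\in J$ have total constant term $-\frac{2mC}{3(m+1)}$, while $2T\lambda'$ has constant term $-\frac{2mC}{m+1}$ and $3\lambda(S-n)$ has constant term $3C$. Therefore
\begin{equation}\label{wall}
\sum_{i\notin J}(\hat\lambda_i-\hat\lambda)(2\hat\omega_i^2+\hat\lambda\hat\lambda_i+1)+\frac{m+9}{3(m+1)}\,\hat\lambda(\hat S-n)=0 .
\end{equation}
Since $\hat\lambda_2=\hat\lambda$, we also have
\begin{equation}\label{wall2}
(m+3)\hat\lambda=-\sum_{i\notin J}\hat\lambda_i,\qquad \hat S=(m+1)\hat\lambda^2+\sum_{i\notin J}\hat\lambda_i^2 .
\end{equation}

\smallskip\noindent
\emph{Step 4: evaluation at $\zeta=\infty$.} By \eqref{tn}, the constant terms of $\bt$ and $\bn$ are $\hat au_2$ and $\hat a(\hat\gamma_2,-\hat\gamma_1,0)$, where $\hat\gamma_1\pm\ii\hat\gamma_2=\zeta^{\pm1}$. So for $i\notin J$,
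\[
\hat\omega_i=-\frac{2\hat ah_i}{\bar p_i\zeta+p_i\zeta^{-1}},\qquad
\hat\lambda_i=\ii\hat a\,\frac{\bar p_i\zeta-p_i\zeta^{-1}}{\bar p_i\zeta+p_i\zeta^{-1}} .
\]
Thus \eqref{wall} is an identity between rational functions of the indeterminate $\zeta$. Put $\nu=k/(m+3)>0$. At $\zeta=\infty$ we have $\hat\omega_i=0$ and $\hat\lambda_i=\ii\hat a$, and then by \eqref{wall2}
\[
\hat\lambda=-\ii\hat a\nu,\qquad \hat S=-(m+1)\nu^2-k .
\]
Substituting these values in \eqref{wall} and dividing by $\ii\hat a$, we find
\[
k(1+\nu)^2+\frac{m+9}{3(m+1)}\,\nu\,\big((m+1)\nu^2+k+n\big)=0 .
\]
The left side is positive, so Case (iii) does not occur.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Suppose that a biharmonic hypersurface of $\mathbb S^{n+1}$ has non-constant mean curvature. Restricting the functions in Lemma \ref{ode} to an integral curve of $e_1$, we get a real solution of \eqref{trace}--\eqref{bih} with $\lambda'\neq0$. By Lemma \ref{alg}, the finitely generated field $\mathcal F$ has transcendence degree exactly one. It is therefore isomorphic over $\mathbb C$ to the field of meromorphic functions on a compact Riemann surface. The non-constant function $\lambda$ has a pole on this surface. We rule this out by comparing leading terms, as in the classical Kovalevskaya--Painlev\'e analysis.

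Let $t\in\mathcal F$ be a local parameter at a pole of $\lambda$. For $z\in\mathcal F$ we have $z'=t'\,dz/dt$, since $\mathcal F$ is algebraic over $\mathbb C(t)$. In particular $t'\neq0$. Write $t'=c\,t^{\delta+1}+\cdots$, where $c\neq0$, $\delta\in\mathbb Z$, and dots denote terms of higher order. Then
\begin{equation}\label{rule2}
z=z_lt^l+\cdots\quad\Longrightarrow\quad z'=lc\,z_lt^{l+\delta}+\cdots .
\end{equation}
Let $q$ be the largest pole order among the $\lambda_i$ and $\omega_i$ at this point. By \eqref{trace}, $q\geq1$. Define complex numbers $\alpha_i,\beta_i,\beta$ by
\[
\omega_i=qc\,\alpha_it^{-q}+\cdots,\qquad \lambda_i=qc\,\beta_it^{-q}+\cdots,\qquad \lambda=qc\,\beta t^{-q}+\cdots .
\]
The $\alpha_i,\beta_i$ are not all zero, and
\begin{equation}\label{sum}
\sum_i\beta_i=-3\beta .
\end{equation}
By \eqref{rule2}, one of the $\lambda_i',\omega_i'$ has order exactly $\delta-q$. The right sides of \eqref{cod} and \eqref{gau} have order at least $-2q$. Hence $\delta\geq-q$, and there are two cases.

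\medskip\noindent
\textbf{Case A.} $\delta>-q$. The coefficients of $t^{-2q}$ in \eqref{cod} and \eqref{gau} give
\[
(\beta_i-\beta)\alpha_i=0,\qquad \alpha_i^2+\beta\beta_i=0 .
\]
If $\beta\neq0$, each $\beta_i$ is $0$ or $\beta$, contrary to \eqref{sum}. So $\beta=0$ and every $\alpha_i$ vanishes. The $\beta_i$ are then not all zero and have sum zero, so two of them, $\beta_i$ and $\beta_j$, are nonzero and distinct. The coefficient of $t^{-4q}$ in \eqref{angle} gives $\beta_i^2\beta_j^2=c_{ij}\beta_i^2\beta_j^2$. Hence $c_{ij}=1$, and $\lambda_i=\lambda_j$ by Lemma \ref{vec}. This contradicts $\beta_i\neq\beta_j$.

\medskip\noindent
\textbf{Case B.} $\delta=-q$. Now the coefficients of $t^{-2q}$ in \eqref{cod} and \eqref{gau} give
\begin{equation}\label{bal}
\beta_i(1+\alpha_i)=\beta\alpha_i,\qquad \alpha_i(1+\alpha_i)=-\beta\beta_i .
\end{equation}
Write the order of $\lambda$ as $qr$. Then $-1\leq r<0$, and $r=-1$ exactly when $\beta\neq0$. The coefficient of $t^{qr-2q}$ in \eqref{bih} gives
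\begin{equation}\label{ind}
r(r-1)=r\sum_i\alpha_i+\beta^2+\sum_i\beta_i^2 .
\end{equation}

\medskip\noindent
\textbf{Case B.1.} $\beta\neq0$. Multiply the two equations in \eqref{bal} by $\alpha_i$ and $\beta_i$, respectively, and subtract. This gives $\alpha_i^2+\beta_i^2=0$. The second equation then reads $\alpha_i=\beta_i^2-\beta\beta_i$, so that by \eqref{sum}
\[
\sum_i\alpha_i=\sum_i\beta_i^2+3\beta^2 .
\]
With $r=-1$, equation \eqref{ind} becomes $2=-2\beta^2$. By \eqref{bal},
\[
\alpha_i(1+\alpha_i)^2=-\beta^2\alpha_i=\alpha_i .
\]
So $(\alpha_i,\beta_i)$ is $(0,0)$ or $(-2,2\beta)$ for each $i$. This contradicts \eqref{sum}.

\medskip\noindent
\textbf{Case B.2.} $\beta=0$, and so $-1<r<0$. By \eqref{bal}, for each $i$ either $\alpha_i=-1$ or $\alpha_i=\beta_i=0$. The set $D=\{i:\alpha_i=-1\}$ has $d\geq1$ elements, and \eqref{sum} and \eqref{ind} become
\begin{equation}\label{last}
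\sum_{i\in D}\beta_i=0,\qquad r(r+d-1)=\sum_{i\in D}\beta_i^2 .
\end{equation}
If $d=1$, this gives $r=0$, which is false. If $d\geq2$, then $r(r+d-1)<0$, so it is enough to show that the $\beta_i$ are real.

For $i,j\in D$, the coefficient of $t^{-4q}$ in \eqref{angle} gives
\begin{equation}\label{tan}
(1+\beta_i\beta_j)^2=c_{ij}(1+\beta_i^2)(1+\beta_j^2).
\end{equation}
If $\beta_i=\pm\ii$ for some $i\in D$, then \eqref{tan} gives $\beta_j=\beta_i$ for all $j\in D$, contrary to \eqref{last}. So we can write $\beta_i=\tan\theta_i$ with $\theta_i\in\mathbb C$. Now \eqref{tan} says that $\cos^2(\theta_i-\theta_j)=c_{ij}\in[0,1]$, which forces $\theta_i-\theta_j$ to be real. Hence all the $\theta_i$ have the same imaginary part $\eta$. Since
\[
\operatorname{Im}\beta_i=\frac{\sinh2\eta}{2|\cos\theta_i|^2}
\]
and the $\beta_i$ have sum zero, $\eta=0$. So the $\beta_i$ are real, and \eqref{last} is impossible.

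\medskip
Every case leads to a contradiction, and Theorem \ref{thm1} is proved. \qed

\section{Proof of Theorem \ref{thm2}}

We sweep out the submanifold by the orbits of a compact group through the points of a great circle. The orbits will all have the same volume. On a suitable space of equivariant maps, their Laplacians will act through a matrix function that we prescribe in advance. The use of Schur's lemma to compute the induced metric follows the theory of equivariant minimal immersions into spheres \cite{dCW}.

Let $\mathcal H$ be the real vector space of traceless Hermitian $4\times4$ matrices, and let $\mathcal V\subset\mathcal H$ be the subspace of real ones. Their dimensions are $15$ and $9$. On Hermitian matrices we use the inner product $\langle X,Y\rangle=\tr(XY)$. We identify a scalar with the corresponding multiple of the identity matrix. A prime now denotes $d/ds$.

Put $f(s)=(\cos s,\sin s,0,0)^{\top}$, $\varepsilon=(0,0,1,0)^{\top}$ and $P=ff^{\top}$. Define
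\[
W(s)=W_0+W_1\cos2s+W_2\sin2s\in\mathcal V,
\]
where
\[
W_0=\begin{pmatrix}\frac32&0&2&-2\\0&\frac32&0&0\\2&0&2&0\\-2&0&0&-5\end{pmatrix},\ 
W_1=\begin{pmatrix}\frac12&0&2&2\\0&-\frac12&0&0\\2&0&0&0\\2&0&0&0\end{pmatrix},\ 
W_2=\begin{pmatrix}0&\frac12&0&0\\\frac12&0&2&2\\0&2&0&0\\0&2&0&0\end{pmatrix}.
\]
Let $\mathcal K\subset\mathcal V$ be the three-dimensional space spanned by $W_0,W_1,W_2$.

\begin{lemma}\label{W}
For every $s$ we have
\begin{equation}\label{Wf}
(W-2)f=4\cos s\;\varepsilon,\qquad (W-2)\varepsilon=4\cos s\;f .
\end{equation}
Moreover $|W|^2=66$, and the orthogonal projection of $P$ onto $\mathcal K$ is $W/33$.
\end{lemma}

\begin{proof}
Written out,
\[
W-2=\begin{pmatrix}
-\sin^2s&\sin s\cos s&4\cos^2s&-4\sin^2s\\
\sin s\cos s&-\cos^2s&4\sin s\cos s&4\sin s\cos s\\
4\cos^2s&4\sin s\cos s&0&0\\
-4\sin^2s&4\sin s\cos s&0&-7
\end{pmatrix},
\]
which gives \eqref{Wf}. The matrices $W_0,W_1,W_2$ are mutually orthogonal, with squared norms $\frac{99}2,\frac{33}2,\frac{33}2$. Their inner products with $P$ are $\frac32,\ \frac12\cos2s,\ \frac12\sin2s$. The other two assertions follow.
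\end{proof}

\begin{lemma}\label{design}
There is a set $\Sigma\subset SO(4)$ of $144$ matrices with rational entries such that, with $\av=\frac1{144}\sum_{\sigma\in\Sigma}$,
\begin{align}
\av\,\sigma^{-1}B\sigma&=\tfrac14\tr B&&\text{for every complex $4\times4$ matrix $B$},\label{s1}\\
\av\,\langle E,\sigma K\sigma^{-1}\rangle\,\sigma L\sigma^{-1}&=\tfrac19\langle K,L\rangle E&&\text{for all }E,K,L\in\mathcal V.\label{s2}
\end{align}
Also, orthonormal bases $\{X_j\}$ of $\mathcal H$ and $\{E_l\}$ of $\mathcal V$ satisfy
\begin{equation}\label{cas}
\sum_{j=1}^{15}X_j^2=\frac{15}4,\qquad \sum_{l=1}^9E_l^2=\frac94 .
\end{equation}
\end{lemma}

\begin{proof}
Identify $\mathbb R^4$ with the quaternions. Let $\Gamma\subset SO(4)$ consist of the maps $v\mapsto pv\bar q$, where $p$ and $q$ run over the group of $24$ units
\[
\pm1,\quad\pm\mathbf i,\quad\pm\mathbf j,\quad\pm\mathbf k,\quad\tfrac12(\pm1\pm\mathbf i\pm\mathbf j\pm\mathbf k).
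\]
This is a group of $288$ rational matrices containing $-1$. Let $\Sigma$ contain one element of each pair $\pm\sigma$. The averages in \eqref{s1} and \eqref{s2} then equal the averages over $\Gamma$.

The sixteen maps $v\mapsto pv\bar q$ with $p,q\in\{1,\mathbf i,\mathbf j,\mathbf k\}$ form a basis of the $4\times4$ matrices. So only scalars commute with $\Gamma$, and \eqref{s1} follows. The nine of these maps with $p,q\neq1$ form a basis of $\mathcal V$. Hence $\mathcal V$, with the action by conjugation, is the outer tensor product of two copies of the three-dimensional representation of the rotation group of the tetrahedron. It is therefore absolutely irreducible, and \eqref{s2} is Schur's orthogonality relation.

The sums in \eqref{cas} do not depend on the bases, so they commute with $\Gamma$ and are scalars. Their traces are $15$ and $9$.
\end{proof}

For $\sigma\in\Sigma$, define a linear form $\ell_\sigma$ on the $27$-dimensional Euclidean space $\mathcal V\otimes\mathcal K$ by
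\[
\ell_\sigma(E\otimes K)=\langle E,\sigma K\sigma^{-1}\rangle .
\]
Let $N$ be a common denominator of the entries of all the matrices $\sigma W_\alpha\sigma^{-1}$, $\alpha=0,1,2$. The elements $2\pi N\,E\otimes W_\alpha$, where $E\in\mathcal V$ has integer entries, generate a lattice $\Lambda$ of rank $27$, and $\ell_\sigma(\Lambda)\subset2\pi\mathbb Z$. Put
\[
\mathbb T^{27}=(\mathcal V\otimes\mathcal K)/\Lambda,\qquad G=SU(4)\times\mathbb T^{27},\qquad M^{43}=G\times(\mathbb R/2\pi\mathbb Z).
\]
For a smooth function $v:\mathbb R/2\pi\mathbb Z\to\mathbb R^4$, define $\Phi[v]:M^{43}\to(\mathbb C^4)^{144}=\mathbb R^{1152}$ by
\[
\Phi[v](U,y,s)=\frac1{12}\Big(e^{\ii\ell_\sigma(y)}\,U\sigma v(s)\Big)_{\sigma\in\Sigma},\qquad U\in SU(4),\ y\in\mathbb T^{27}.
\]
Then $|\Phi[v]|=|v(s)|$. The map in Theorem \ref{thm2} is
\[
\phi=\Phi[f]:M^{43}\to\mathbb S^{1151}.
\]

\begin{lemma}\label{lap}
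The map $\phi$ is an immersion, and the Laplacian of the induced metric satisfies
\begin{equation}\label{D}
(43-\Delta)\Phi[v]=\Phi\big[v''+v+\mu(W-2)v\big],\qquad \mu=\frac{72}{289}.
\end{equation}
\end{lemma}

\begin{proof}
For $X\in\mathcal H$ and $Y\in\mathcal V\otimes\mathcal K$, let $(X,Y)$ denote the left-invariant vector field on $G$ with flow $(U,y)\mapsto(Ue^{\ii tX},y+tY)$. Applying it once or twice to $\Phi[v]$ replaces $\sigma v$ in the $\sigma$-component by
\begin{equation}\label{act}
\ii\,(X+\ell_\sigma(Y))\,\sigma v\qquad\text{or}\qquad-(X+\ell_\sigma(Y))^2\sigma v,
\end{equation}
respectively. We have $|\partial_s\phi|=|f'|=1$. By \eqref{s1} and $f'\perp f$,
\[
\av\,(\sigma f')^{\top}(X+\ell_\sigma(Y))\sigma f=0,
\]
so $\partial_s\phi$ is orthogonal to $d\phi(X,Y)$. The induced tensor is therefore $ds^2+g_s$, where $g_s$ is left-invariant on $G$ and is given by
\[
|d\phi(X,Y)|^2=\av\Big(f^{\top}\sigma^{-1}X^2\sigma f+2\ell_\sigma(Y)\,\langle X,\sigma(P-\tfrac14)\sigma^{-1}\rangle+\ell_\sigma(Y)^2\Big).
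\]
Here we used $\tr X=0$ to replace $P$ by $P-\frac14\in\mathcal V$.

Fix $s$. Choose an orthonormal basis $K_0,K_1,K_2$ of $\mathcal K$ with $K_0=W(s)/\sqrt{66}$, and write $Y=\sum_\alpha Y_\alpha\otimes K_\alpha$. By Lemma \ref{W}, the projection of $P-\frac14$ onto $\mathcal K$ is
\[
\frac W{33}=\rho K_0,\qquad\text{where }\rho=\sqrt{2/33}.
\]
So \eqref{s1} and \eqref{s2} give
\begin{align*}
|d\phi(X,Y)|^2&=\frac14|X|^2+\frac{2\rho}9\langle X,Y_0\rangle+\frac19|Y|^2\\
&=\frac14\Big|X+\frac{4\rho}9Y_0\Big|^2+\frac19\big(\kappa|Y_0|^2+|Y_1|^2+|Y_2|^2\big),
\end{align*}
where $\kappa=1-\frac49\rho^2=\frac{289}{297}$. This form is positive definite, so $\phi$ is an immersion.

The forms belonging to different values of $s$ differ by an orthogonal transformation of $\mathcal K$. Hence the volume form of $g_s$ does not depend on $s$. Since $G$ is compact, left-invariant vector fields are divergence free for $g_s$. It follows that on $G\times\{s\}$
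\[
-\Delta=\partial_s^2+\sum_ZZ^2,
\]
where $Z$ runs over any $g_s$-orthonormal basis of left-invariant vector fields. With $X_j$ and $E_l$ as in \eqref{cas}, such a basis consists of the four families
\[
(2X_j,0),\qquad(0,3E_l\otimes K_1),\qquad(0,3E_l\otimes K_2),\qquad
\frac3{\sqrt\kappa}\Big(-\frac{4\rho}9E_l,\ E_l\otimes K_0\Big).
\]
We sum $(X+\ell_\sigma(Y))^2$ over each family, using \eqref{cas} and the fact that $\sigma K_\alpha\sigma^{-1}$ is a unit vector in $\mathcal V$. The first three families give $15$, $9$ and $9$. The fourth gives
\begin{align*}
\frac9\kappa\sum_l\Big(\langle E_l,\sigma K_0\sigma^{-1}\rangle-\frac{4\rho}9E_l\Big)^2
&=\frac9\kappa\Big(1+\frac{4\rho^2}9-\frac{8\rho}9\,\sigma K_0\sigma^{-1}\Big)\\
&=\frac9\kappa\Big(\kappa+\frac{16}{297}-\frac8{297}\,\sigma W\sigma^{-1}\Big)\\
&=9-\mu\,\sigma(W-2)\sigma^{-1}.
\end{align*}
By \eqref{act}, $-\Delta\Phi[v]=\Phi[v''-42v+\mu(W-2)v]$, which is \eqref{D}.
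\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The functions $f$ and $\cos s\;\varepsilon$ both satisfy $v''+v=0$. By \eqref{D} and \eqref{Wf},
\[
\tau=(43-\Delta)\phi=4\mu\,\Phi[\cos s\;\varepsilon].
\]
So $43|\vec H|=|\tau|=4\mu|\cos s|=\frac{288}{289}|\cos s|$. Using \eqref{D} and \eqref{Wf} once more, we get
\[
(43-\Delta)\tau=16\mu^2\,\Phi[\cos^2s\;f]=|\tau|^2\phi .
\]
By Lemma \ref{amb}, $\phi$ is biharmonic.

Now let $n>43$, and let $\iota:\mathbb S^{n-43}\to\mathbb R^{n-42}$ be the inclusion, so that $\Delta\iota=(n-43)\iota$. The tensor product $\phi\otimes\iota$ is an isometric immersion of the Riemannian product $M^{43}\times\mathbb S^{n-43}$ into the unit sphere of $\mathbb R^{1152}\otimes\mathbb R^{n-42}$. On the product,
\[
(n-\Delta)(\phi\otimes\iota)=\tau\otimes\iota,\qquad
(n-\Delta)(\tau\otimes\iota)=|\tau\otimes\iota|^2\,\phi\otimes\iota .
\]
By Lemma \ref{amb} this immersion is biharmonic, and it has $n|\vec H|=\frac{288}{289}|\cos s|$.
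\end{proof}

\end{document}
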